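\documentclass[leqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{main}{Theorem}
\newtheorem{teo}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\def\A{\mathcal A}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\T{\mathcal T}
\def\I{\mathcal I}
\def\HH{\mathfrak H}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\tn{\theta_{\mathrm{null}}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Triple points of theta divisors in dimension six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
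\maketitle

\begin{abstract}
Casalaina-Martin determined the principally polarized abelian fivefolds whose theta divisor has a triple point. We extend this description to every dimension $g\ge6$. In a family with simple very general member and codimension less than $\lfloor\frac13\dim\A_g\rfloor$, all triple points of the general member are two-torsion. If there are any, the family lies in one irreducible subvariety of codimension $g$, the analogue of the locus of cubic threefolds. It follows that the full triple point locus has exactly three components of codimension $g$. For $g\ge9$ all other components have codimension at least $2g-3$, and this is sharp.
\end{abstract}

\section*{Introduction}

Let $\A_g$ be the moduli space of complex principally polarized abelian varieties (ppavs) of dimension $g$. Theta divisors are taken symmetric, and a \emph{triple point} is a point of multiplicity at least three. Let $S_3\subset\A_g$ be the locus of ppavs whose theta divisor has a triple point.

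The basic example is the intermediate Jacobian of a smooth cubic threefold. By a theorem of Mumford (see \cite{B82}), its theta divisor has a single singular point, and the tangent cone there is the cubic. Building on \cite{CMF}, Casalaina-Martin \cite{CM} proved a converse. An indecomposable member of $S_3\subset\A_5$ is such an intermediate Jacobian or a hyperelliptic Jacobian. In both cases the triple point is unique, hence two-torsion, and the ppav lies in the closure $\bar I$ of the locus of cubic threefolds. The proof rests on Prym varieties, which no longer fill $\A_g$ when $g\ge6$.

In high dimension triple points need not be two-torsion, as the general Jacobian of genus $g\ge9$ shows. Our main result is that, for simple abelian varieties, the five-dimensional picture persists up to a codimension of one third of $\dim\A_g$.

\begin{main}\label{thm1}
Let $g\ge6$. There is an irreducible subvariety $I_g\subset S_3$, of codimension $g$ in $\A_g$, with the following property. Suppose that $Y\subseteq S_3$ is an irreducible subvariety containing a simple abelian variety, and that
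$$\codim_{\A_g}Y<\left\lfloor\frac{g(g+1)}6\right\rfloor .$$
Then $Y\subseteq I_g$, and on the theta divisor of a general member of $Y$ every triple point is two-torsion and has multiplicity exactly three.
\end{main}

This leads to a description of the large components of $S_3$, with no simplicity assumption. Recall that in dimension at least four the locus $N_0$ of singular theta divisors has two components, $\tn$ and $N_0'$. For $W\subseteq\A_{g-g'}$, write $\A_{g'}W\subseteq\A_g$ for the locus of products of a ppav of dimension $g'$ with a member of $W$.

\begin{main}\label{thm2}
Let $g\ge6$.
\begin{itemize}
\item[\rm(a)] The locus $S_3$ has codimension $g$. Its irreducible components of this codimension are $I_g$, $\A_1\tn$ and $\A_1N_0'$.
\item[\rm(b)] There are other components. If $g\ge9$, they all have codimension at least $2g-3$, and $\A_2N_0'$ is a component of codimension $2g-3$.
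\end{itemize}
\end{main}

For $g=5$, part (a) is the theorem of \cite{CM}, with $I_5=\bar I$, and there are no other components. For general $g$, Ciliberto and van der Geer \cite{CvdG} showed that $\codim S_3\ge3$. Grushevsky and Salvati Manni \cite{GSM} showed that $\A_1\tn$ and $\A_1N_0'$ are components, conjectured that $\codim S_3=g$, and expected smaller components to exist. Grushevsky and Hulek \cite{GH} studied the two-torsion triple points by degeneration, for $g\le5$. Bounds for the singularities of an individual theta divisor, the other theme of \cite{CM}, have been pursued in \cite{MuP,MeP,HJ}; we do not use them.

The difficulty in both theorems lies with the following points. Call a triple point \emph{exceptional} if it is not two-torsion, or if its multiplicity is at least four. Call an irreducible subvariety of the universal family $\X_g$ exceptional if its general point is an exceptional triple point. Exceptional points satisfy more equations than $\X_g$ has dimensions, but they occur on products in codimension linear in $g$. Theorem \ref{thm1} comes from a quadratic bound in the Hodge generic case.

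\begin{main}\label{thm3}
Let $\Y\subset\X_g$ be an exceptional subvariety whose image in $\A_g$ is Hodge generic. Then $\codim\Y\ge g(g+7)/6$ if $g\ge8$, and $\codim\Y\ge16$ if $g=7$.
\end{main}

The proof is an induction on $g$. We degenerate the abelian variety while controlling the position of the triple point, so that the limit has both an exceptional point and a second singular point which determines the extension class. This raises the codimension by the codimension of the singular locus of the limit. If that singular locus is large, the heat equation gives the bound directly.

The use of the heat equation goes back to Andreotti and Mayer \cite{AM}, and that of rank one degenerations to \cite{Mu83,Deb,CvdG,GSM}. The idea of reaching the boundary through non-simple abelian varieties, found by the Ax--Schanuel theorem, is taken from Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}; see also \cite{Iz,ACZ}. We combine it with the vanishing of the top Hodge class on the boundary \cite{CMOP} and with a curvature argument in the spirit of \cite{KS}. Section 1 develops these tools. Section 2 applies them to triple points, and the theorems are proven in Sections 2.2 and 2.3.

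\section{Preliminaries}

\subsection{Hodge generic subvarieties}

For $\tau$ in the Siegel space $\HH_g$, the theta divisor of $\C^g/(\Z^g+\tau\Z^g)$ is the zero set of $\theta(\tau,z)=\sum_{n\in\Z^g}\exp(\pi i\,n^T\tau n+2\pi i\,n^Tz)$. The universal family $\X_g$ is taken with a level $M$ structure, where $4\mid M$, and we replace $M$ by a multiple when convenient. Subvarieties are closed and irreducible. A hat denotes the full preimage in $\HH_g$ or $\HH_g\times\C^g$. The \emph{base} of $\Y\subseteq\X_g$ is its image in $\A_g$. A subvariety of $\A_g$ is \emph{Hodge generic} if it contains a point with Mumford--Tate group $\mathrm{GSp}_{2g}$. Its very general point then has this property, and is simple.

Write $z=a'+\tau a$ with $a,a'\in\R^g$, and put $\beta=dz-d\tau\,a$. If $V$ is the tangent space of the abelian variety, then $(Q,\beta)=(d\tau,\beta)$ identifies the tangent space of $\X_g$ with $\Sym^2V\oplus V$, equivariantly for $\Sp_{2g}(\R)$. Cotangent vectors to $\HH_g$ are quadratic forms on $V$.

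We use two results from the literature throughout.

\begin{teo}[Beauville \cite{B77}, Debarre \cite{Deb}]\label{N0}
In dimension at least four, $N_0$ is the union of two irreducible divisors $\tn$ and $N_0'$. The theta divisor of a general member of $\tn$ has one singular point, which is two-torsion. That of a general member of $N_0'$ has exactly two, $x_0$ and $-x_0$. These are ordinary double points.
\end{teo}

\begin{teo}[Ax--Schanuel \cite{MPT,Gao}]\label{AS}
Let $Y\subseteq\A_g$ be a subvariety and $L\subseteq\Sym^2\C^g$ an affine linear subspace. If $U\subseteq L\cap\hat Y$ is a connected complex submanifold of positive dimension containing a Hodge generic point, then $\dim U\le\dim Y-\codim L$.

The same holds for $\Y\subseteq\X_g$ and $L\subseteq\Sym^2\C^g\times\C^g$, provided that $\tau$ is nonconstant on $U$ and that $U$ contains a point $(\tau,z)$ with $\tau$ Hodge generic and $z$ not torsion.
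\end{teo}

Indeed, by Theorem 1.1 of \cite{MPT} and of \cite{Gao}, the smallest weakly special subvariety containing the image of $U$ has dimension at most $\dim L+\dim Y-\dim U$ (with $\Y$ for $Y$ in the second case). A weakly special subvariety of $\A_g$ of positive dimension through a Hodge generic point is $\A_g$. A weakly special subvariety of $\X_g$ dominating $\A_g$ is a torsion multisection or $\X_g$.

\begin{lem}
Suppose $Y\subset\A_g$ is not Hodge generic, and let $T\subset\Sym^2V$ be the tangent space to $\hat Y$ at a very general point $A$. Then one of the following holds.
\begin{itemize}
\item[\rm(i)] $T\subseteq\bigoplus\Sym^2V_i$ for a decomposition $V=\bigoplus V_i$ with at least two nonzero summands. These have equal dimensions if $A$ is simple.
\item[\rm(ii)] $T\subseteq V_1\cdot V_2$ for a decomposition $V=V_1\oplus V_2$.
\item[\rm(iii)] $\dim T\le g$.
\end{itemize}
\end{lem}

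\begin{proof}
We have $T\subseteq\mathfrak g^{-1,1}$, where $\mathfrak g\ne\mathfrak{sp}_{2g}$ is the complexified Lie algebra of the Hodge group of $A$. If $A$ is not simple, (i) holds. Otherwise, by Albert's classification, $\mathrm{End}(A)\otimes\R$ is a product of copies of one matrix algebra over $\R$, $\C$ or $\mathbb H$, with conjugate transposition as Rosati involution. The diagonal idempotents give (i), unless the algebra is $\R$, $\C$ or $\mathbb H$ itself. In the last two cases the eigenspaces of a square root of $-1$ give (ii).

In the first case $\mathfrak g$ is semisimple and acts irreducibly on $H_1(A,\C)$. The Hodge grading has only two weights, so it comes from one simple factor. Write $H_1(A,\C)=H'\otimes H''$, with this factor acting on $H'$ and the others on $H''$. Then $V=V'\otimes H''$ and $T\subseteq V'\otimes V'\otimes\epsilon$, where $\epsilon\in H''\otimes H''$ is the invariant tensor. If $\dim H''>1$, an orthogonal basis for $\epsilon$ gives (i), or a Lagrangian splitting gives (ii).

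If $\dim H''=1$, Satake's classification \cite{Sat} leaves two kinds of symplectic representations. One is $\bigwedge^n\C^{2n}$ with $n\ge3$ odd and $\dim\mathfrak g^{-1,1}=2n-1$. The other is a spin or half-spin representation of $\mathfrak{so}_{n+2}$ with $n\ge9$ and $\dim\mathfrak g^{-1,1}=n$. Both satisfy (iii).
\end{proof}

\begin{cor}\label{special}
In the situation of the lemma, let $g\ge3$.
\begin{itemize}
\item[\rm(a)] $\codim Y\ge g$, unless $T=\Sym^2V_1\oplus\Sym^2V_2$ with $V=V_1\oplus V_2$.
\item[\rm(b)] If $A$ is simple, then $\codim Y\ge g^2/4$.
\item[\rm(c)] For all $\xi,\xi'\in V^*$, the map $Q\mapsto(Q\xi,Q\xi')$ has rank at most $2g-2$ on $T$.
\end{itemize}
\end{cor}

\begin{proof}
Parts (a) and (b), and (c) in case (iii), are dimension counts. In case (i) the rank on $\Sym^2V_i$ is at most $2\dim V_i-1$. In case (ii), write $\xi=\xi_1+\xi_2$ with $\xi_i\in V_i^*$. Then $Q(\xi,\xi_1-\xi_2)=0$ on $T$, so each of $Q\xi$ and $Q\xi'$ has rank at most $g-1$.
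\end{proof}

\subsection{Conormal quadrics}

\begin{lem}\label{rank}
Let $Y\subset\A_g$ be Hodge generic. Suppose the conormal bundle of the smooth locus of $\hat Y$ contains a locally closed complex submanifold which consists of quadrics of rank $r\ge1$ and is submersive over $\hat Y$, with fibres of dimension $e\ge1$. Then
$$\dim Y+e\le gr-\binom r2=\dim\A_g-\binom{g-r+1}2 .$$
\end{lem}

\begin{proof}
Consider the pairs $(\tau,\Xi)$, with $\Xi$ a $g\times r$ matrix, such that $(\tau,\Xi\Xi^T)$ lies in the submanifold. They form a manifold of dimension $\dim Y+e+\binom r2$. Map it to $\C^{2gr}$ by $(\tau,\Xi)\mapsto(\Xi,H)=(\Xi,\tau\Xi)$. The form $\mathrm{tr}(\Xi^TdH-H^Td\Xi)$ pulls back to $\mathrm{tr}(\Xi^Td\tau\,\Xi)$, which vanishes by conormality. Its differential is a symplectic form, so the map has rank at most $gr$.

Take the fibre through a point of maximal rank with $\tau$ Hodge generic. It embeds in $L\cap\hat Y$, where $L=\{\tau:\tau\Xi=H\}$ has codimension $gr-\binom r2$. Its dimension is at least $\dim Y+e-\codim L$. Since $e\ge1$, Theorem \ref{AS} forces the fibre to have dimension zero. This gives the inequality.
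\end{proof}

Conormal quadrics come from the heat equation. Let $\phi(\tau,z)$ be a holomorphic solution of the heat equations satisfied by $\theta$. Suppose that, for $\tau$ in an open part of $\hat Y$, the function $\phi(\tau,\cdot)$ has multiplicity exactly $m\ge2$ at a holomorphically varying point $z(\tau)$, with leading form $f$. Differentiating $\partial_z^J\phi(\tau,z(\tau))=0$ for $|J|=m-2$ shows that \emph{all partial derivatives of $f$ of order $m-2$ are conormal to $\hat Y$.}

The bounds in the next proposition are the Hodge generic cases of those predicted in \cite{CvdG} and \cite{GSM}.

\begin{pro}\label{conormal}
Let $\Y\subset\X_g$ have Hodge generic base $Y$. Put $k=\dim\Y-\dim Y$ and $r=g-k$.
\begin{itemize}
\item[\rm(a)] If $\Y$ consists of singular points of theta divisors, then $\codim Y\ge\binom{k+2}2$.
\item[\rm(b)] If $\Y$ consists of triple points, then $\dim\Y\le gr-\binom{r+1}2$. In particular $\codim\Y\ge2g$.
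\end{itemize}
\end{pro}

\begin{proof}
Pass to a Zariski open subset of $\Y$ which is smooth over its image and on which the multiplicity $m$ is constant. Let $\Sigma\subset A$ be a very general fibre and $f_x$ the leading form of $\theta$ at $x\in\Sigma$. The derivatives of $\theta$ of order $m-1$ vanish on $\Sigma$, so $\partial_\zeta f_x=0$ for $\zeta\in T_x\Sigma$. Hence every quadric $q$ obtained by differentiating $f_x$ has $T_x\Sigma$ in its kernel.

A given $q\ne0$ arises from only finitely many $x\in\Sigma$. Otherwise, since the condition on $x$ is algebraic, some curve in $A$ would be everywhere tangent to the proper subspace $\ker q$. This is impossible because $A$ is simple.

For (a), fix $J$ with $|J|=m-2$ and $\partial^Jf_x\ne0$ generically. The multiples of these quadrics sweep out dimension $k+1$ and have rank at most $r$. By Lemma \ref{rank}, $\codim Y\ge k+1+\binom{k+1}2$.

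For (b), fix $J$ with $|J|=m-3$ such that the cubic $\partial^Jf_x$ is generically nonzero. Say it depends on $r'\le r$ essential variables. Its first derivatives form an $r'$-dimensional space of quadrics of rank at most $r'$, and these spaces sweep out dimension $r'+k$. Lemma \ref{rank} gives $\dim Y+k\le gr'-\binom{r'+1}2$. The right side is nondecreasing for $r'\le g$, and its value at $r'=g$ is $\dim\X_g-2g$.
\end{proof}

\begin{lem}\label{heat}
Let $g\ge3$, let $Y\subseteq\A_g$ be any subvariety, and let $\phi$ be a solution of the heat equations. Suppose $\phi(\tau,\cdot)$ has finite multiplicity at least three at a holomorphically varying point $z(\tau)$, for $\tau$ in an open part of $\hat Y$. Then $\codim Y\ge g$, and the general tangent space of $Y$ is not of the form $\Sym^2V_1\oplus\Sym^2V_2$ with $V=V_1\oplus V_2$.
\end{lem}

\begin{proof}
At a general point there is a nonzero cubic whose first derivatives are all conormal. They cannot all lie in $V_1^*\cdot V_2^*$, because a cubic monomial contains two variables from the same summand. This proves the second claim. By Corollary \ref{special}(a) we may now assume that $Y$ is Hodge generic. If the cubic has $r'$ essential variables, Lemma \ref{rank} gives $\codim Y\ge r'+\binom{g-r'+1}2\ge g$.
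\end{proof}

\subsection{Degenerations of torus rank one}

From now on $h=g-1\ge3$. Choose a smooth projective compactification $\bar\X$ of $\X_h$ mapping to a smooth toroidal compactification of its base. Let $\lambda_i$ be the Chern classes of the Hodge bundle, and put $\nu=\lambda_h\lambda_{h-1}$. Let $\tilde\nu$ be the corresponding Chern form of the Hodge metric. For a subvariety $S\subset\bar\X$ of dimension $2h-1$, it is known that
\begin{equation}\label{nu}
\nu\cdot S=0\ \text{ if $S$ lies in the boundary},\qquad \nu\cdot S=\int_{S\cap\X_h}\tilde\nu\ \text{ otherwise}.
\end{equation}
The first statement holds because $\lambda_h$ vanishes on the boundary \cite[Theorem 3]{CMOP}. For the second, see \cite{Mu77} and \cite[\S5]{CKS}.

Let $\mathcal L$ be a relatively very ample symmetric line bundle on $\X_h$, trivial along the zero section. Let $\eta$ be the first Chern class of an extension to $\bar\X$. The curvature $\omega$ of the canonical metric on $\mathcal L$ is a positive multiple of $i\sum\beta_l\wedge\bar\beta_l$ in unitary coordinates, and $[n]^*\omega=n^2\omega$.

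\begin{lem}\label{degree}
Let $j\in\{0,1\}$, and let $S\subset\bar\X$ be a subvariety of dimension $2h-1+j$. Then $\nu\eta^j\cdot S\ge0$. Moreover:
\begin{itemize}
\item[\rm(a)] The number is positive if there are a smooth point of $S\cap\X_h$ and covectors $\xi,\xi'$ such that $(Q\xi,Q\xi')$, together with $\xi(\beta)$ when $j=1$, is injective on the tangent space.
\item[\rm(b)] The number is zero if $S$ lies in the boundary, or if its base is not Hodge generic, or if $j=1$ and $S\cap\X_h$ lies in a torsion multisection.
\end{itemize}
\end{lem}

\begin{proof}
In unitary coordinates the curvature matrix of the Hodge bundle is a positive multiple of $Q\wedge\bar Q$. Expanding its principal minors shows that the $n$-th Chern form is a positive multiple of
$$\sum_{|K|=n}\ \int_{|\xi|=1}\ \bigwedge_{l\in K} i\,(Q\xi)_l\wedge\overline{(Q\xi)_l}.$$
So $\tilde\nu$ is an average of decomposable nonnegative forms. It is nonzero on a space of dimension $2h-1$ exactly when some $(Q\xi,Q\xi')$ is injective on it. The case $j=0$ now follows from \eqref{nu} and Corollary \ref{special}(c).

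Let $j=1$. In each case of (b), a multiple of $\eta\cdot S$ is represented by a cycle to whose components the case $j=0$ of (b) applies. For the remaining claims it is enough to prove, for $S$ not in the boundary, that
$$\nu\eta\cdot S\ge\int_S\chi\,\tilde\nu\wedge\omega$$
for every smooth function $0\le\chi\le1$ with compact support in the smooth locus of $S\cap\X_h$.

Choose a line bundle $\mathcal N$ from the base such that $\mathcal L\otimes\mathcal N$ is generated by finitely many algebraic sections, and let $\varphi:\X_h\to\mathbb P^N$ be the resulting map. Then $\varphi^*\omega_{FS}=\omega+\alpha+dd^cF$, where $\alpha$ comes from the base and $F$ is a smooth function. Apply \eqref{nu} to the preimage in $S$ of a general hyperplane under $\varphi\circ[n]$, and average over the hyperplanes. For a fixed extension $\bar{\mathcal N}$ this gives
\begin{align*}
\nu\,(n^2\eta+c_1(\bar{\mathcal N}))\cdot S&=\int_{S\cap\X_h}\tilde\nu\wedge[n]^*\varphi^*\omega_{FS}\\
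&\ge\int_S\chi\,\tilde\nu\wedge(n^2\omega+\alpha)+\int_S(F\circ[n])\,dd^c\chi\wedge\tilde\nu .
\end{align*}
Since $\X_h$ is proper over its base, the functions $F\circ[n]$ are uniformly bounded on the support of $\chi$. Divide by $n^2$ and let $n\to\infty$.
\end{proof}

Write
$$\tau=\begin{pmatrix}t&b^T\\ b&\sigma\end{pmatrix},\qquad z=(w,x),\qquad a=(a_1,a_2),$$
with $\sigma\in\HH_h$, $b,x\in\C^h$ and $a_2\in\R^h$. Let $(B,\Theta_B)$ be the ppav with period matrix $\sigma$.

\begin{pro}\label{degenerate}
Let $\Y\subseteq\X_g$ have Hodge generic base $Y$, with $\dim Y\ge3g-3$. Suppose that either
\begin{itemize}
\item[\rm(0)] $\Y$ lies in a section of order dividing $M$; or
\item[\rm(1)] $\Y$ lies in no torsion multisection, and $\dim\Y\ge3g-1$.
\end{itemize}
Then $\hat\Y$ contains a sequence along which $\im t\to\infty$, $a_1$ is a rational constant, and $(\sigma,b,x)$ converges in $\HH_h\times\C^{2h}$. In the limit $B$ is Hodge generic, $b\ne0$ in $B$, and $b\in\frac Md(\Z^h+\sigma\Z^h)$ for some $d$ prime to $M$. In particular $2b\ne0$ in $B$. In case {\rm(1)}, moreover, $2a_1\notin\Z$ and the limit of $x$ is not torsion.
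\end{pro}

\begin{proof}
Let $j\in\{0,1\}$ be the number of the case.

\emph{Step 1.} For independent $\xi_1,\xi_2,\xi_3\in\C^g$, consider the linear map $\rho(\tau,z)=(\tau\xi_1,\tau\xi_2,\tau\xi_3)$, with the further components $\xi_1^Tz$ and $\xi_2^Tz$ when $j=1$. It has rank $3g-3+2j$. We claim that for general $\xi_i$ its restriction to $\hat\Y$ has the same rank at some smooth point $y$.

If not, its fibres through very general points have dimension greater than $\dim\Y-(3g-3+2j)\ge0$. The matrix $\tau$ is nonconstant on these fibres. This is clear if $j=0$. If $j=1$, then $\xi_1$ and $\xi_2$ cut the vertical tangent space of $\Y$ down to dimension
$$\max(0,\dim\Y-\dim Y-2)\le\dim\Y-(3g-1).$$
This contradicts Theorem \ref{AS}, and the claim follows.

The rank at $y$ does not change if $dz$ is replaced by $\beta$. So maximal rank is an open condition on $\xi_1,\xi_2,\xi_3\in V^*$ which is preserved by $\Sp_{2g}(\R)$. Let $e_1=(1,0,\dots,0)$. The orbit of the line $\R e_1$ under the principal congruence group $\Gamma(M)$ is dense among the real lines in $V$, as one sees from high powers of transvections. After moving $y$ by $\Gamma(M)$ and perturbing $\xi_1$, we may therefore assume that $\ker\xi_1$ is the Hermitian orthogonal complement of $e_1$.

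\emph{Step 2.} The point $y$ lies on $P=\{b=\mu'+\sigma\mu\}$ for unique $\mu,\mu'\in\R^h$, and our normalization says that $\xi_1=(1,-\mu)$ up to scale. The coordinates
$$t'=t-\mu^T\sigma\mu,\qquad w'=w-\mu^Tx,\qquad\sigma,\qquad x$$
identify $P$ with $(\HH_1\times\C)\times(\HH_h\times\C^h)$. On $P$ we have $w'=c+a_1t'$ with $c$ real. Also
$$d\tau\,\xi_1=(dt-\mu^Tdb,\ db-d\sigma\,\mu),\qquad\xi_1^Tz=w'.$$
Subtracting multiples of $\xi_1$, we may take $\xi_2=(0,\xi)$ and $\xi_3=(0,\xi')$. Step 1 then gives three facts at $y$:
\begin{itemize}
\item $\hat\Y$ is transverse to $P$;
\item the function $t'$ if $j=0$, or the pair $(t',w')$ if $j=1$, is a submersion on $\hat\Y\cap P$;
\item the tangent space to its fibre, viewed in $\HH_h\times\C^h$, contains a subspace $T_0$ of dimension $2h-1+j$ satisfying the condition of Lemma \ref{degree}(a).
\end{itemize}
These persist under small perturbations. So we may assume $(\mu,\mu')\in\frac Md\Z^{2h}\setminus\Z^{2h}$, with $d$ prime to $M$. If $j=0$, then $c$ and $a_1$ are rational and locally constant on $\hat\Y\cap P$. If $j=1$, move $y$ in $\hat\Y\cap P$ so that they are rational and $2a_1\notin\Z$. We now fix $c$ and $a_1$.

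\emph{Step 3.} Over $P$ the abelian varieties are isogenous to products of an elliptic curve and $B$, and $w'=c+a_1t'$ is a torsion section of the elliptic factor. So the inclusion of $\{w'=c+a_1t'\}\subset P$ descends to an algebraic map $C\times\X_h'\to\X_g$. Here $C$ is a modular curve, and $\X_h'$ is the quotient of $\HH_h\times\C^h$ by $\Gamma(M')\ltimes M'\Z^{2h}$ for a suitable $M'$. After rescaling $x$, this is the universal family of level $M'$, and Lemma \ref{degree} applies to it.

Cut the preimage of $\Y$ by hypersurfaces through $y$. We obtain a subvariety $R\subset C\times\X_h'$ of dimension $2h+j$ which is smooth over $C$ at $y$, with vertical tangent space $T_0$. Its closure in $\bar C\times\bar\X$ is flat over $\bar C$. By Lemma \ref{degree}, $\nu\eta^j$ has positive degree on the fibre through $y$. Hence it has positive degree on some component of the fibre over the cusp $t'=i\infty$.

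By Lemma \ref{degree}(b), a very general point of this component lies in $\X_h'$, has $B$ Hodge generic, and is not torsion if $j=1$. Approach it by points of $R$, and lift these to $P$. This is the required sequence.
\end{proof}

\section{Triple points}

\subsection{General statements}

Put $u=e^{\pi it+2\pi iw}$, $v=e^{\pi it-2\pi iw}$ and $p=uv$. Up to a finite group, $(\sigma,b,p)$ are local coordinates on Mumford's partial compactification $\A_g'$ \cite{Mu83}. Its boundary $p=0$ parametrizes pairs $(B,b)$ with $b\in B$. We have
\begin{equation}\label{FJ}
\theta(\tau,z)=\Phi:=\sum_{n\in\Z}u^{n(n+1)/2}\,v^{n(n-1)/2}\,\theta(\sigma,x+nb),
\end{equation}
and $\Phi$ is holomorphic in $(\sigma,b,x,u,v)$ across $uv=0$. The operator $\frac1{2\pi i}\partial_w$ becomes $D=u\partial_u-v\partial_v$, and
\begin{equation}\label{du}
u\,\partial_u\Phi=\tfrac12(D^2+D)\Phi .
\end{equation}
When $a_1$ and $(\sigma,b,x)$ stay in compact sets,
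\begin{equation}\label{size}
\begin{aligned}
\log|u|&=-\pi(1+2a_1)\im t+O(1),\\
\log|v|&=-\pi(1-2a_1)\im t+O(1).
\end{aligned}
\end{equation}

\begin{lem}\label{limit}
Consider a sequence of ppavs tending to $(B,b)$, each with a triple point $z$. After lattice translations, changes of sign of $z$, and passage to a subsequence, the coordinates of $z$ tend to a limit $(x,u,0)$ of one of two types:
\begin{itemize}
\item[\rm(i)] $u\ne0$, the points $x$ and $x+b$ are singular on $\Theta_B$, and
$$\Hess\theta(\sigma,x)+u\Hess\theta(\sigma,x+b)=0;$$
\item[\rm(ii)] $u=0$, the point $x$ is a triple point of $\Theta_B$, and $x+b\in\Theta_B$.
\end{itemize}
\end{lem}

\begin{proof}
Arrange that $a$ and $a'$ are bounded and $-\frac12\le a_1\le0$. By \eqref{size}, $u$ is bounded and $v\to0$. At a limit point, all derivatives of $\Phi$ of order at most two in $D$ and $x$ vanish. So does $\partial_u\Phi$, by \eqref{du}. On $v=0$ we have $\Phi=\theta(\sigma,x)+u\,\theta(\sigma,x+b)$, and the lemma follows.
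\end{proof}

Consider the odd half period $z_0=((1-t)/2,-b/2)$, and write $z=z_0+(s/2\pi i,\,y)$. Then $u=-e^s$, and
$$\psi:=e^{-s/2}\Phi=\sum_n(-1)^np^{n(n-1)/2}e^{(n-\frac12)s}\,\theta\big(\sigma,y+(n-\tfrac12)b\big)$$
is odd in $(s,y)$. Let $\I$ be the analytic set in the coordinates $(\sigma,b,p)$ on which the $g$ first derivatives of $\psi$ vanish at $(s,y)=0$. For $p\ne0$ this says that $z_0$ is a triple point. For $p=0$ it says that $b/2\in\Sing\Theta_B$, as observed in \cite{GSM}.

\begin{lem}\label{local1}
Suppose $b/2$ is an ordinary double point of $\Theta_B$.
\begin{itemize}
\item[\rm(a)] At $(\sigma,b,0)$ the set $\I$ is smooth of codimension $g$ and transverse to the boundary, and the cubic term of $\psi$ is not a cone.
\item[\rm(b)] If also $\Sing\Theta_B=\{\pm b/2\}$ and $2b\ne0$ in $B$, then the ppavs near $(B,b)$ have no triple point other than possibly $z_0$. In particular they have no exceptional point.
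\end{itemize}
\end{lem}

\begin{proof}
Write $\theta(\sigma,b/2+y)=f_2+f_3+\cdots$, with $f_2$ nondegenerate. On $p=0$ the equations of $\I$ are $\theta(\sigma,b/2)=0$ and $\nabla\theta(\sigma,b/2)=0$. The differential of the first involves only $d\sigma$, and is nonzero by the heat equation. The differentials of the others are independent in $db$. The cubic term of $\psi$ is $-(sf_2+2f_3)$, whose first derivatives are independent because $f_2$ is nondegenerate. This proves (a).

For (b), apply Lemma \ref{limit} to a sequence of triple points. The limit has type (i). Since $b$ and $2b$ are nonzero in $B$, it has $x=-b/2$ after a lattice translation. The Hessians of $\theta$ at $\pm b/2$ are equal, so $u=-1$. Thus we may assume $(s,y)\to0$. The map $(s,y)\mapsto\Hess\psi$ vanishes at the origin for all $(\sigma,b,p)$, because $\psi$ is odd. By (a), its differential there is injective at the limit. So for nearby parameters the origin is its only zero in a fixed neighbourhood.
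\end{proof}

\begin{lem}\label{local2}
Suppose $\Theta_B$ has a unique singular point $x_0$, of multiplicity three, whose cubic term is not a cone. If $x_0+b$ is a smooth point of $\Theta_B$, then the ppavs near $(B,b)$ have no exceptional point.
\end{lem}

\begin{proof}
Since $b\ne0$, every limit in Lemma \ref{limit} has type (ii), with $x=x_0$. The point $x_0$ is an odd half period. Translate $z$ by the half period whose first characteristic is zero and whose others are those of $x_0$. Up to a unit, \eqref{FJ} keeps its form, with $\theta(\sigma,\cdot)$ replaced by an odd function $\vartheta=f_3+\cdots$, and the limit becomes $x=u=v=0$.

Now $\Phi$ changes sign under $(x,u,v)\mapsto(-x,v,u)$. So does the map $(\Hess_x\Phi,\,D\nabla_x\Phi)$, which therefore vanishes on $\{x=0,\ u=v\}$. Its linear part in $(x,u,v)$ at the limit is
$$\big(\Hess f_3(x)+(u-v)\Hess\vartheta(b),\ (u-v)\nabla\vartheta(b)\big).$$
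This is injective as a function of $(x,u-v)$. Hence nearby triple points satisfy $x=0$ and $u=v$, and are two-torsion. They have multiplicity three because $f_3\ne0$.
\end{proof}

\subsection{Exceptional points and the proof of Theorem \ref{thm3}}

The next proposition is the inductive step.

\begin{pro}\label{step}
Let $g\ge7$, and let $\Y\subset\X_g$ be exceptional, with Hodge generic base and $\dim\Y\ge4g-8$. Then there are an exceptional $\Y'\subset\X_h$ with Hodge generic base, and an integer $k\ge0$, such that
$$\codim\Y\ge\codim\Y'+h-k,\qquad\codim\Y'\ge\binom{k+2}2+h-k.$$
\end{pro}

\begin{proof}
Let $\T_m\subset\X_g$ be the locus of points of multiplicity at least $m$. After enlarging $\Y$, we may assume that it is a component of $\T_3$ not contained in the two-torsion, or a component of $\T_4$ contained in the two-torsion. The general fibre of $\Y$ over its base $Y$ has dimension at most $g-5$, since otherwise Proposition \ref{conormal}(b) would give $\dim\Y\le4g-10$. Thus $\dim Y\ge3g-3$. Also $\dim\Y\ge3g-1$. So Proposition \ref{degenerate} applies, after raising the level if $\Y$ is torsion.

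The group $\Sp_{2g}(\Z)$, combined with suitable translations by half periods, preserves $\T_m$. It acts linearly on $2z$, and transitively on the values of $2z$ of a given finite order. It is also transitive on the half periods of each parity.

\emph{Case 1: $\Y$ is not two-torsion.} We claim that the sequence of Proposition \ref{degenerate} can be chosen with $2a_1\notin\Z$, and with $2x\ne0$ in $B$ in the limit. This is part of the proposition if $\Y$ is not torsion. If it is torsion, first use $\Sp_{2g}(\Z)$ to arrange $2a_1\notin\Z$ and $2a_2\notin\Z^h$. Then $x=(a_2'+\sigma a_2)+a_1b$. The first summand is killed by $M$ but not by $2$, and the second is killed by $d$. As $d$ is prime to $M$, the claim follows.

After a lattice translation, and replacing $\Y$ by $-\Y$ if necessary, we have $-\frac12<a_1<0$. This changes $x$ by a sign and a multiple of $b$, so still $2x\ne0$. By \eqref{size}, both $u$ and $v_1=v/u$ tend to zero.

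In the coordinates $(\sigma,b,x,u,v_1)$ the equations of $\T_3$ are holomorphic across $uv_1=0$. Hence the closure of the image of $\hat\Y$ is analytic, of pure dimension $\dim\Y$. Let $W$ be a component, through the limit point, of its intersection with $\{u=v_1=0\}$. Then $\dim W\ge\dim\Y-2$. On $W$, the point $x$ is a triple point of $\Theta_B$. Moreover the holomorphic function
$$u^{-1}D\Phi=\sum_n n\,u^{n^2-1}v_1^{n(n-1)/2}\theta(\sigma,x+nb)$$
and its $x$-gradient vanish on $W$. At $u=v_1=0$ only the term $n=1$ survives. So $x+b\in\Sing\Theta_B$ on $W$.

\emph{Case 2: $\Y\subseteq\T_4$ is two-torsion.} We may assume $a_1=0$, so that $u,v\to0$ along the sequence. Define $W$ as before, using the coordinates $(u,v)$ and the equations of $\T_4$. On $W$, the point $x$ has multiplicity at least four on $\Theta_B$. By \eqref{du}, $\partial_u\Phi$ and its $x$-gradient vanish on $W$. So again $x+b\in\Sing\Theta_B$.

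In both cases let $\Y'\subset\X_h$ be the Zariski closure of the image of $W$ under $(\sigma,x)$. It is exceptional, and its base $Z$ is Hodge generic. Let $k$ be the dimension of $\Sing\Theta_B$ for general $B\in Z$. For fixed general $(\sigma,x)$, the point $b$ lies in $\Sing\Theta_B-x$. Therefore
$$\dim\Y-2\le\dim W\le\dim\Y'+k.$$
Since $\dim\X_g-\dim\X_h=h+2$, this is the first inequality. The second follows from $\dim\Y'\le\dim Z+k$ and Proposition \ref{conormal}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Put $\kappa_6=12$, $\kappa_7=16$, and $\kappa_g=g(g+7)/6$ for $g\ge8$. We prove $\codim\Y\ge\kappa_g$ by induction. The case $g=6$ is Proposition \ref{conormal}(b).

Let $g\ge7$. If $\dim\Y\le4g-9$, then $\codim\Y\ge g(g+3)/2-4g+9\ge\kappa_g$. Otherwise Proposition \ref{step} and the induction hypothesis give
$$\codim\Y\ge\max\big(\kappa_h+h-k,\ G(k)\big),\qquad G(k)=\binom{k+2}2+2(h-k).$$
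The polynomial $G$ is increasing for $k\ge1$.

For $g=7,8$ we have $\kappa_g-\kappa_h=4$, so we may assume $k\ge h-3$. Then $G(k)\ge16$ for $g=7$, and $G(k)\ge21$ for $g=8$, as required.

For $g\ge9$ we have $\kappa_g-\kappa_h=(h+4)/3$, so we may assume $3(h-k)\le h+3$. Then
$$G(k)-\kappa_g\ge G\Big(\frac{2h-3}3\Big)-\frac{(h+1)(h+8)}6=\frac{h^2-9h+12}{18},$$
which is positive because $h\ge8$.
\end{proof}

In dimension six we need one more unit of codimension, and here we use the classification of \cite{CM}.

\begin{pro}\label{six}
If $Y\subset\A_6$ is Hodge generic and its general member has an exceptional point, then $\dim Y\le14$.
\end{pro}

\begin{proof}
Suppose $\dim Y\ge15$, and apply Proposition \ref{degenerate} to the zero section over $Y$. The boundary of $Y$ in $\A_6'$ then has a component $\Delta$, of dimension at least $14$, whose very general point $(B,b)$ has $B$ Hodge generic and $2b\ne0$. This point is a limit of ppavs with exceptional points. We rule out both cases of Lemma \ref{limit}.

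By \cite{CM}, a simple $B\in\A_5$ with a triple point is the intermediate Jacobian of a smooth cubic threefold (ten moduli) or a hyperelliptic Jacobian (nine moduli), and its triple point is unique. In case (ii), the bound $\dim\Delta\ge14$ therefore forces $B$ to be an intermediate Jacobian and $x+b$ to be a general point of $\Theta_B$. The tangent cone at $x$ is the smooth cubic \cite{B82}. This contradicts Lemma \ref{local2}.

In case (i), the triples $(B,x,x+b)$ contain an irreducible family of dimension at least $14$ dominating $\Delta$. Let $Z\subset\A_5$ be its base, and $k$ the general dimension of $\Sing\Theta_B$ over $Z$. By Proposition \ref{conormal}(a),
$$14\le\dim Z+2k\le15-\binom{k+2}2+2k .$$
So $k\le1$, and both inequalities are equalities.

If $k=1$, then $x$ moves in a curve while $x+b$ stays fixed. The Hessians along this curve are generically nonzero, and are all proportional to one quadric. The curve is tangent to the kernel of that quadric, which is impossible as $B$ is simple.

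If $k=0$, then $Z$ is a component of $N_0$. Since $b\ne0$, Theorem \ref{N0} gives $Z=N_0'$ and $\{x,x+b\}=\{\pm x_0\}$. This contradicts Lemma \ref{local1}(b).
\end{proof}

\begin{cor}\label{exceptional}
Let $g\ge6$, and let $Y\subset\A_g$ be a subvariety containing a simple abelian variety. If its general member has an exceptional point, then $\codim Y\ge\lfloor g(g+1)/6\rfloor$.
\end{cor}

\begin{proof}
The very general member of $Y$ is simple. If $Y$ is not Hodge generic, use Corollary \ref{special}(b). Otherwise use Proposition \ref{six} when $g=6$. When $g\ge7$, choose an exceptional $\Y$ with base $Y$. Then $\codim Y\ge\codim\Y-g$, and Theorem \ref{thm3} applies.
\end{proof}

\subsection{The triple point locus}

Throughout this section $g\ge6$. By Lemma \ref{heat}, $\codim S_3\ge g$. We first treat non-simple abelian varieties.

\begin{pro}\label{nonsimple}
If a subvariety $Y\subseteq S_3$ has no simple member, then $Y\subseteq\A_1N_0$ or $\codim Y\ge2g-3$.
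\end{pro}

\begin{proof}
A component of $\hat Y$ lies in $\gamma(\HH_{g'}\times\HH_{g-g'})$ for some $\gamma\in\Sp_{2g}(\Q)$ and $1\le g'\le g/2$. The inclusion is strict by Lemma \ref{heat}. If $g'\ge2$, then $\codim Y\ge g'(g-g')+1\ge2g-3$.

Let $g'=1$. If the general member of $Y$ has an elliptic curve as a principally polarized factor, the other factor has a singular theta divisor, and $Y\subseteq\A_1N_0$. Otherwise its theta divisor contains no translate of an abelian subvariety of dimension $h$.

Let $\phi$ be the pullback of $\theta$ by $\gamma$, multiplied by the usual automorphy factor; it again solves the heat equations. Choose an algebraic multisection of triple points over $Y$, and regard a branch of it as a submanifold of $(\HH_1\times\C)\times(\HH_h\times\C^h)$. Fix a general value $(t,w)$ of its first projection. This fixes an elliptic curve and a point on it, which is an algebraic condition. So the remaining $\sigma$ fill an open part of $\hat Z$, for a subvariety $Z\subseteq\A_h$ with $\dim Z\ge\dim Y-2$.

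With $(t,w)$ fixed, $\phi$ solves the heat equations in $(\sigma,x)$. Over a general point of $Z$ it is not identically zero in $x$, and it has a triple point. Lemma \ref{heat} gives $\codim Z\ge h$. Hence $\codim Y\ge g+h-2=2g-3$.
\end{proof}

Let $S_3^{\rm odd}\subseteq S_3$ be the locus where an odd two-torsion point is a triple point. On a level cover it is a union of sets defined by $g$ equations, the gradient of an odd theta function. So it has pure codimension $g$.

\begin{pro}\label{odd}
We have $S_3^{\rm odd}=\A_1\tn\cup I_g$, where $I_g$ is irreducible, Hodge generic and of codimension $g$. A general member of $I_g$ has exactly one triple point.
\end{pro}

\begin{proof}
By Theorem \ref{N0}, $S_3^{\rm odd}$ contains $\A_1\tn$ but not $\A_1N_0'$. Let $\Delta_0$ be the closure, in the boundary of $\A_g'$, of the set of pairs $(B,2x_0)$ with $B\in N_0'$ general. It is irreducible. By Lemma \ref{local1}(a), it lies in the closure of $S_3^{\rm odd}$. It does not lie in the closure of $\A_1\A_h$, whose boundary points have $B$ decomposable or $b=0$. So $S_3^{\rm odd}$ has a component other than $\A_1\tn$.

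Let $Y$ be any such component. It is Hodge generic, by Proposition \ref{nonsimple} and Corollary \ref{special}(b), and $\dim Y=\dim\A_h\ge3g-3$. All odd half periods are equivalent under $\Sp_{2g}(\Z)$. We may therefore apply Proposition \ref{degenerate} to a family of triple points over $Y$ lying in the section $z_0$. We obtain a component of $\I$ which lies over the closure of $Y$ and contains a boundary point with $B$ Hodge generic and $2b\ne0$.

Let $\Delta$ be a component of its boundary through this point. Then $\dim\Delta=\dim\A_h-1$, and $b/2\in\Sing\Theta_B$ on $\Delta$. Let $Z\subset\A_h$ be the Zariski closure of the image of $\Delta$, and $k$ the general dimension of $\Sing\Theta_B$ over $Z$. By Proposition \ref{conormal}(a),
$$\binom{k+2}2\le\codim Z\le k+1 .$$
So $k=0$, and $Z$ is a component of $N_0$. Since $2b\ne0$, it is $N_0'$. Thus the closure of $Y$ contains $\Delta_0$, and $2b\ne0$ at a general point of $\Delta_0$.

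By Lemma \ref{local1}, near such a point the closure of $S_3$ is the image of the single smooth germ $\I$. Hence $Y$ is unique, and its general member has only the triple point $z_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Corollary \ref{exceptional}, a general member of $Y$ has no exceptional point. So its triple points are two-torsion of multiplicity three, and $Y\subseteq S_3^{\rm odd}$. Since $Y$ has a simple member, Proposition \ref{odd} gives $Y\subseteq I_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The three loci in (a) are distinct, irreducible, of codimension $g$ and contained in $S_3$. Let $Y$ be a component of $S_3$ with
$$\codim Y<\min\big(2g-3,\ \lfloor g(g+1)/6\rfloor\big).$$
If $Y$ has a simple member, then $Y=I_g$ by Theorem \ref{thm1}. Otherwise $Y$ is $\A_1\tn$ or $\A_1N_0'$, by Proposition \ref{nonsimple}. The minimum exceeds $g$ for $g\ge6$, and it equals $2g-3$ for $g\ge9$. This proves (a) and the bound in (b).

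The locus $\A_2N_0'$ is irreducible of codimension $2g-3$. The triple points of its general member are $C\times\{\pm x_0\}$, where $C$ is the theta divisor of the surface. None of them is two-torsion, and there is no elliptic factor. So $\A_2N_0'$ lies in $S_3$, but in none of the three components in (a). For $g\ge9$ it is therefore a component.
\end{proof}

\begin{rem}
We do not claim that the constant in Theorem \ref{thm1} is optimal. Jacobians give simple families with exceptional points whose dimension is linear in $g$, and we do not know whether faster growth is possible. For $g=6,7,8$ the proof shows that the other components of $S_3$ have codimension at least $7$, $9$ and $12$. Whether the bound $2g-3$ holds in these three dimensions is left open.
\end{rem}

\begin{thebibliography}{99}
\small
\bibitem{ACZ} Y. Andr\'e, P. Corvaja and U. Zannier, \emph{The Betti map associated to a section of an abelian scheme}, with an appendix by Z. Gao, Invent. Math. 222 (2020).
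\bibitem{AM} A. Andreotti and A. Mayer, \emph{On period relations for abelian integrals on algebraic curves}, Ann. Scuola Norm. Sup. Pisa 21 (1967).
\bibitem{B77} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977).
\bibitem{B82} A. Beauville, \emph{Les singularit\'es du diviseur $\Theta$ de la jacobienne interm\'ediaire de l'hypersurface cubique dans $\mathbb P^4$}, Lecture Notes in Math. 947 (1982).
\bibitem{CMOP} S. Canning, S. Molcho, D. Oprea and R. Pandharipande, \emph{Tautological projection for cycles on the moduli space of abelian varieties}, arXiv:2401.15768.
\bibitem{CM} S. Casalaina-Martin, \emph{Cubic threefolds and abelian varieties of dimension five. II}, Math. Z. 260 (2008).
\bibitem{CMF} S. Casalaina-Martin and R. Friedman, \emph{Cubic threefolds and abelian varieties of dimension five}, J. Algebraic Geom. 14 (2005).
\bibitem{CKS} E. Cattani, A. Kaplan and W. Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
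\bibitem{CvdG} C. Ciliberto and G. van der Geer, \emph{Andreotti--Mayer loci and the Schottky problem}, Doc. Math. 13 (2008).
\bibitem{Deb} O. Debarre, \emph{Le lieu des vari\'et\'es ab\'eliennes dont le diviseur th\^eta est singulier a deux composantes}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).
\bibitem{Gao} Z. Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compos. Math. 156 (2020).
\bibitem{GH} S. Grushevsky and K. Hulek, \emph{Principally polarized semi-abelic varieties of small torus rank, and the Andreotti--Mayer loci}, arXiv:1103.1858.
\bibitem{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.
\bibitem{GSM} S. Grushevsky and R. Salvati Manni, \emph{The loci of abelian varieties with points of high multiplicity on the theta divisor}, Geom. Dedicata 139 (2009).
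\bibitem{HJ} S. Huang and Z. Jiang, \emph{GV-subschemes and hyperelliptic Jacobians}, arXiv:2611.15799.
\bibitem{Iz} E. Izadi, \emph{Density and completeness of subvarieties of moduli spaces of curves or abelian varieties}, Math. Ann. 310 (1998).
\bibitem{KS} S. Keel and L. Sadun, \emph{Oort's conjecture for $A_g\otimes\C$}, J. Amer. Math. Soc. 16 (2003).
\bibitem{MeP} F. Meng and M. Popa, \emph{The generic vanishing conjecture and singularities of theta divisors}, arXiv:2611.24361.
\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).
\bibitem{Mu77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
\bibitem{Mu83} D. Mumford, \emph{On the Kodaira dimension of the Siegel modular variety}, Lecture Notes in Math. 997 (1983).
\bibitem{MuP} M. Musta\c{t}\u{a} and M. Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019).
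\bibitem{Sat} I. Satake, \emph{Holomorphic imbeddings of symmetric domains into a Siegel space}, Amer. J. Math. 87 (1965).
\end{thebibliography}

\end{document}
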